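\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\miss}{miss}

\begin{document}

\title{Radon numbers have polynomial slope}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a convexity space with Radon number $r$, let $r_k$ be the number of points needed to force a partition into $k$ parts whose convex hulls share a point.
P\'alv\"olgyi proved $r_k\le c(r)\cdot k$ with a triply exponential $c(r)$.
We prove $r_k=O(r^3\log^2 r\cdot k)$, without any separation axiom.
We also construct spaces in which $r_k=\Omega(r^2k)$ for all large $k$, so the weak Eckhoff conjecture $r_k=O(rk)$ is false.
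\end{abstract}

\section{Introduction}

A \emph{convexity space} $(X,\cC)$ consists of a nonempty set $X$ and an intersection-closed family $\cC$ of its subsets, called \emph{convex sets}, with $\emptyset,X\in\cC$.
We write $\conv(S)$ for the smallest convex set that contains $S$.
The $k$-th \emph{Radon number} (or Tverberg number) $r_k$ is the least $n$ such that every $n$ points can be divided into $k$ parts whose convex hulls have a common point, and $r=r_2$ is \emph{the} Radon number.
A family of sets is \emph{intersecting} if all its members have a common point.
The \emph{Helly number} is the least $h$ such that every finite non-intersecting family of convex sets has a non-intersecting subfamily of at most $h$ members.
Levi \cite{Levi} showed that $h<r$.
For examples and background, see Holmsen's survey \cite{Survey}.

For the usual convex sets of $\R^d$, the theorems of Radon \cite{Radon} and Tverberg \cite{Tverberg} give $r_k=(r-1)(k-1)+1$.
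Calder \cite{Calder} and Eckhoff \cite{Eckhoff} asked if this is an upper bound in every convexity space.
Jamison \cite{Jamison} proved $r_k\le r^{\lceil\log_2k\rceil}$.
Bukh \cite{Bukh} found spaces that exceed the conjectured value by one, and he proved $r_k=O(k^2\log^2k)$ for fixed $r$.
Using the fractional Helly theorem of Holmsen and Lee \cite{HL}, P\'alv\"olgyi \cite{Pal} obtained $r_k\le c(r)\cdot k$, where $c(r)$ is about $r^{r^{r^{\log r}}}$.
Whether $r_k=O(rk)$ was asked in \cite{BS,Pal} and \cite[Problem 7]{Survey}, and this bound is now called the \emph{weak Eckhoff conjecture}.

Later progress concerns \emph{separable} spaces.
Here one assumes that halfspaces (convex sets with convex complement) separate any two disjoint convex sets (axiom $S_4$), or any convex set from any point outside it (axiom $S_3$).
Under $S_4$, Alon and Smorodinsky \cite{AS} proved $r_k=O(rk^2\log k)$, and Keller and Smorodinsky \cite{KS} proved $r_k=O(r^2k\log k)$ for $k>r$.
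Under $S_3$, Cho, Holmsen, Jung and Liu \cite{CHJL} proved $r_k=O(h\log h\cdot rk)$.
For general spaces, \cite{CHJL,KS} report no improvement of P\'alv\"olgyi's constant, and both list the weak Eckhoff conjecture as open.
We show that the constant is polynomial in every convexity space.

\begin{thm}\label{main}
Let $2\le h\le r$. Every convexity space with Radon number at most $r$ and Helly number at most $h$ satisfies
\[ r_k=O(h^2\log^2h\cdot rk), \]
with an absolute implied constant. In particular, $r_k=O(r^3\log^2r\cdot k)$.
\end{thm}

So the weak Eckhoff conjecture holds for all spaces of bounded Helly number.
In general it fails, even for separable spaces.

\begin{thm}\label{lower}
For all integers $2\le h\le d$ there is a convexity space satisfying $S_3$ and $S_4$, with Helly number $h$ and Radon number at most $10d$, in which $r_k>hdk/4$ for every $k\ge 2h^2d\,4^d$.
\end{thm}

Taking $h=d$, we see that the best possible $c(r)$ lies between $\Omega(r^2)$ and $O(r^3\log^2r)$.
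Theorem \ref{lower} also shows that the bound of \cite{CHJL} is sharp up to its factor $\log h$.

The proofs in \cite{AS,CHJL,KS} use the VC-dimension of the halfspaces, and a general space may have no nontrivial halfspaces at all.
Our substitute is the following Helly-type theorem, in which the dimension $n$ plays no role.
Let $\gamma$ be the standard Gaussian measure on $\R^n$.
Call a map on $\R^n$ \emph{simple} if it takes finitely many values, each on a Borel set.

\begin{thm}\label{local}
In the setting of Theorem \ref{main}, let $R\ge4000\sqrt{hr\ln h}$ and let $C\colon\R^n\to\cC$ be simple.
Suppose that $\{C(z)\mid z\in B\}$ is intersecting for every Euclidean ball $B$ of radius $R$.
Then there is an $x\in X$ with $\gamma\{z\mid x\notin C(z)\}\le2e^{-R^2/8}$.
\end{thm}

As in \cite{Bukh,Pal}, we show that the hulls of a few random subsets usually meet, and as in \cite{Pal} we finish with a fractional Helly theorem.
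We need a version of the latter that loses only a factor $2^{O(r)}$, which is Lemma \ref{fh}.
To prove Theorem \ref{local}, we reveal the Gaussian vector $z$ through a sequence of noisy observations, an idea taken from Eldan's stochastic localization \cite{Eldan}.
When $z$ is known to within distance $R$, we can name a point of $C(z)$.
The main work is to show that a single observation is of little help in this task.

\bigskip
\noindent
\textbf{\large Repeated points}
\smallskip

One can define $r_k$ with sets or with multisets of points; see \cite{Pal}.
The two definitions agree for $k=2$, and both of our bounds hold for both definitions.
We work with multisets, which gives the stronger form of Theorem \ref{main}.
To obtain Theorem \ref{lower} for distinct points, replace $X$ by $X\times\mathbb N$ and each convex set $C$ by $C\times\mathbb N$.
This preserves $r$, $h$ and the two separation axioms, and it turns copies of a point into different points.

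\section{Proofs}

Until the proof of Theorem \ref{lower}, we fix $(X,\cC)$, $r$ and $h$ as in Theorem \ref{main}.
The intersection of the empty family is $X$, and $[n]=\{1,\ldots,n\}$.

\bigskip
\noindent
\textbf{\large A fractional Helly lemma}
\smallskip

We start with the two-part case of an argument of Holmsen and Lee \cite{HL}.

\begin{lem}\label{cube}
If $D_0^\sigma$ and $D_1^\sigma$ are disjoint convex sets for each $\sigma\in\{0,1\}^r$, then $\bigcap_\sigma D^\sigma_{\sigma_a}=\emptyset$ for some $a\in[r]$.
\end{lem}
\begin{proof}
Otherwise pick $x_a\in\bigcap_\sigma D^\sigma_{\sigma_a}$ for each $a$.
For some $\sigma$, the hulls of $\{x_a\mid\sigma_a=0\}$ and $\{x_a\mid\sigma_a=1\}$ meet.
But they are contained in $D_0^\sigma$ and $D_1^\sigma$, respectively.
\end{proof}

The next proof uses the linear programming duality between light covers and spread measures, which is familiar from Talagrand's work on thresholds \cite{Tal}.

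\begin{lem}\label{fh}
Let $C$ be a random convex set with finitely many values, and let $0<\eps\le1$.
If $h$ independent copies of $C$ have empty intersection with probability at most $\eps^h$, then $\Pr(x\notin C)\le2^{8r}\eps$ for some $x\in X$.
\end{lem}
\begin{proof}
Let $V$ be the set of values of $C$.
In this proof $Q$ always denotes a nonempty subset of $V$ with $|Q|\le h$.
Its weight is $w(Q)=\prod_{v\in Q}(\Pr(C=v)/\eps)$, and the weight of a family $\cS$ of such sets is $w(\cS)=\sum_{Q\in\cS}w(Q)$.
A subset of $V$ is \emph{$\cS$-free} if it contains no member of $\cS$.
We call $\cS$ \emph{$j$-good} if every union of $j$ $\cS$-free sets is intersecting.

The family of all non-intersecting $Q$ is $1$-good, by the definition of $h$.
Its members of size $i$ have total weight at most $\eps^{h-i}/i!$, so its weight is less than $2$.
We prove the following doubling step.
\begin{quote}
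If $\cS$ is $j$-good and $w(\cS)\le M$, where $M\ge2^{6r+2}$, then there is a $2j$-good family of weight at most $2M$.
\end{quote}
This suffices. After $\lceil\log_2h\rceil$ steps we have an $h$-good family $\cS$ of weight at most $2h\cdot2^{6r+2}\le2^{8r}$.
Any $h$ of the sets $v\in V$ with $\{v\}\notin\cS$ meet, so all of them contain some point $x$, and $\Pr(x\notin C)\le\eps\, w(\cS)$.

For the doubling step, define a \emph{configuration} to be a sequence $(I_1,\ldots,I_{2j})$ of disjoint, possibly empty, $\cS$-free sets whose union is non-intersecting and has size at most $h$.
It \emph{uses} $Q$ if $Q\subseteq I_l$ for some $l$.
Each configuration uses at least one and at most $2^h$ sets.
If every configuration uses a member of some family $\cT$, then $\cS\cup\cT$ is $2j$-good.
Indeed, a non-intersecting union of $2j$ $(\cS\cup\cT)$-free sets has a non-intersecting subset of size at most $h$, and this gives a configuration that uses no member of $\cT$.

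Let $W$ be the minimum of $\sum_Qw(Q)y_Q$ over all $y\ge0$ such that, for each configuration, the sum of $y_Q$ over the sets it uses is at least $1$.
If $W\le2^{-h}M$, then $\cT=\{Q\mid y_Q\ge2^{-h}\}$ has weight at most $M$ and finishes the step.
Suppose that $W>2^{-h}M$.
By duality, there is a random configuration that uses each $Q$ with probability at most $\beta w(Q)$, where $\beta=2^h/M$.
Take independent copies $(I_1^\sigma,\ldots,I_{2j}^\sigma)$ of it for $\sigma\in\{0,1\}^r$, and put
\[ J_{a,l}=\bigcup_\sigma I^\sigma_{l+j\sigma_a}\qquad(a\in[r],\ l\in[j]). \]
If some $Q\in\cS$ lies in some $J_{a,l}$, then we can label the elements of $Q$ by vectors $\sigma$ so that each nonempty label class is used by the corresponding copy.
The number $s$ of labels that occur is at least $2$, as the sets $I_l^\sigma$ are $\cS$-free.
A given $Q$ has at most $2^{rs}s^h\le2^{2rs}$ labelings with $s$ labels, and each of them has this property with probability at most $\beta^sw(Q)$.
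So the probability that some $J_{a,l}$ is not $\cS$-free is at most
\[ M\sum_{s\ge2}(2^{2r}\beta)^s\le2M\left(\frac{2^{3r}}M\right)^2\le\frac12. \]
Fix an outcome in which all $J_{a,l}$ are $\cS$-free.
Since $\cS$ is $j$-good, $\bigcup_lJ_{a,l}$ is intersecting for every $a$.
This contradicts Lemma \ref{cube}, if we let $D_0^\sigma$ be the intersection of the members of $I_1^\sigma\cup\dots\cup I_j^\sigma$, and $D_1^\sigma$ that of the members of $I_{j+1}^\sigma\cup\dots\cup I_{2j}^\sigma$.
\end{proof}

\bigskip
\noindent
\textbf{\large Gaussian tools}
\smallskip

All Gaussian vectors below are standard, and $|\cdot|$ is the Euclidean norm.
We use three classical inequalities; see \cite{BLM,LT}.
\begin{itemize}
\item \emph{Concentration.} If $F$ is $L$-Lipschitz, $z$ is Gaussian and $s\ge0$, then $\Pr(F(z)\ge\E F(z)+s)\le e^{-s^2/(2L^2)}$.
\item \emph{Isoperimetry.} If $\gamma(\Omega)\ge\frac12$ and $s\ge 0$, then $\gamma\{z\mid\dist(z,\Omega)>s\}\le e^{-s^2/2}$.
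\item \emph{Khintchine's inequality.} If $v_i\in\R^n$, $p\ge2$ and the $\omega_i$ are independent uniform signs, then $(\E|\sum\omega_iv_i|^p)^{1/p}\le\sqrt p\,(\sum|v_i|^2)^{1/2}$.
\end{itemize}
For a Borel set $A$ let $\lambda(A)=\sqrt{2\ln(1/\gamma(A))}\in[0,\infty]$.
We also need the standard shift estimate
\begin{equation}\label{shift}
\lambda(A+v)\ge\lambda(A)-|v|.
\end{equation}
To verify it, we may assume that $0<|v|<\lambda(A)<\infty$.
H\"older's inequality with exponent $p=\lambda(A)/|v|$ then gives
\[ \gamma(A+v)=\int_Ae^{-\langle v,z\rangle-|v|^2/2}\,d\gamma(z)\le\gamma(A)^{1-1/p}e^{(p-1)|v|^2/2}=e^{-(\lambda(A)-|v|)^2/2}. \]

\begin{lem}\label{signs}
Let $\gamma(\Omega)\ge\frac12$, $p\ge2$ and $\rho\ge6\sqrt p$.
Let $z_1,\ldots,z_m\in\R^n$ be independent Gaussian vectors, and put $y_\omega=m^{-1/2}\sum_i\omega_iz_i$ for $\omega\in\{\pm1\}^m$.
The probability that $\dist(y_\omega,\Omega)\ge\rho$ for at least an $e^{-p}$ fraction of all $\omega$ is at most $e^{-\rho^2m/(72p)}$.
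\end{lem}
\begin{proof}
Let $F(z_1,\ldots,z_m)=(\E_\omega\dist(y_\omega,\Omega)^p)^{1/p}$.
By the triangle inequality in $L^p$ and Khintchine's inequality, $F$ is $\sqrt{p/m}$-Lipschitz on $\R^{mn}$.
Each $y_\omega$ is Gaussian, so isoperimetry gives
\[ \E F^p\le\int_0^\infty ps^{p-1}e^{-s^2/2}\,ds=2^{p/2}\,\Gamma(p/2+1)\le p^{p/2}. \]
Thus $\E F\le\sqrt p\le\rho/6$.
The event in the lemma implies $F\ge\rho/e\ge\E F+\rho/6$, and we apply concentration.
\end{proof}

\bigskip
\noindent
\textbf{\large One noisy observation}
\smallskip

From now on, let
\[ N=1000r,\quad \eta=\frac1{\sqrt{hN}},\quad \kappa=\sqrt{1-\eta^2},\quad u=\sqrt{3\ln h},\quad b=6u. \]
Given a simple map $\phi\colon\R^n\to X$, define for $0<\alpha<1$, $D\subseteq X$ and $y\in\R^n$
\[ q_\alpha(D,y)=\gamma\{\xi\mid\phi(\alpha y+\sqrt{1-\alpha^2}\,\xi)\notin D\},\qquad
\lambda_\alpha(D,y)=\sqrt{2\ln\frac1{q_\alpha(D,y)}}. \]
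By \eqref{shift}, we have
\begin{equation}\label{lip}
\lambda_\alpha(D,y')\ge\lambda_\alpha(D,y)-\frac\alpha{\sqrt{1-\alpha^2}}\,|y-y'|.
\end{equation}
The function $q_\alpha(D,\cdot)$ is continuous and depends only on the trace of $D$ on the finite range of $\phi$, so all the sets considered below are Borel.
Say that $D$ is \emph{likely at} $z$ if $\lambda_\eta(D,z)\ge b$.

\begin{lem}\label{center}
For every simple $\phi\colon\R^n\to X$ and every finite $\cF\subseteq\cC$, there are $x\in X$ and $\Omega\subseteq\R^n$ with $\gamma(\Omega)\ge\frac12$ such that $x$ lies in every member of $\cF$ that is likely at some point of $\Omega$.
\end{lem}
\begin{proof}
Let $\alpha=1/\sqrt N$, so that $\eta=\alpha/\sqrt h$ and $\alpha/\sqrt{1-\alpha^2}=1/\sqrt{N-1}$.
Call $y\in\R^n$ \emph{splitting} if there are disjoint convex sets $D_+,D_-$ with $q_\alpha(D_+,y)\le\frac1{100}$ and $q_\alpha(D_-,-y)\le\frac1{100}$.
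Let $\Omega_0$ be the set of vectors that are not splitting.

\smallskip
\emph{Step 1: $\gamma(\Omega_0)\ge\frac12$.}
Choose Gaussian vectors $g_1,\ldots,g_N$ and a uniform $\sigma\in\{\pm1\}^N$, all independently.
Let $\mathcal E$ be the event that there are disjoint convex sets $D_+,D_-$ and a set $T\subseteq[N]$ of size $N/50$ such that $\phi(g_a)\in D_{\sigma_a}$ for all $a\notin T$.

Fix the $g_a$ and $T$.
The possible restrictions of $\sigma$ to $[N]\setminus T$ shatter no $r$ indices, since any $r$ points have a Radon partition.
By the Sauer--Shelah lemma \cite{Sauer,Shelah}, there are at most $\sum_{i<r}\binom Ni$ such restrictions.
(Halfspaces are counted in this way in \cite{AS}.)
As $\sum_{i\le N/50}\binom Ni\le2^{0.15N}$, summing over $T$ and over the signs on $T$ gives
\[ \Pr(\mathcal E)\le2^{-N}\cdot2^{0.15N}\cdot2^{N/50}\cdot2^{0.15N}\le\tfrac14. \]
On the other hand, $y=\alpha\sum_a\sigma_ag_a$ is Gaussian, and given $(\sigma,y)$, each $g_a$ is distributed as $\alpha\sigma_ay+\sqrt{1-\alpha^2}\,\xi$ with a Gaussian $\xi$.
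If $D_+,D_-$ show that $y$ is splitting, then the conditional expectation of the number of $a$ with $\phi(g_a)\notin D_{\sigma_a}$ is at most $N/100$.
Markov's inequality gives $\Pr(\mathcal E)\ge\frac12(1-\gamma(\Omega_0))$, and the claim follows.

\smallskip
\emph{Step 2: if $(z,C)$ is a random pair such that $z$ is Gaussian and $C\in\cF$ is always likely at $z$, then $\Pr(x\notin C)<\frac1{2h}$ for some $x\in X$.}
Take independent copies $(z_i,C_i)$ of the pair, $i\in[h]$.
Let $\rho=u\sqrt{N-1}$, and define
\[ L_i(y)=\frac{z_i}{\sqrt h}+\sqrt{1-\frac1h}\;y,\qquad\Omega_i=\{y\mid\lambda_\alpha(C_i,L_i(y))\ge5u\}. \]
The set $\Omega_i$ depends only on $(z_i,C_i)$.
Since $\alpha^2(1-\frac1h)+1-\alpha^2=1-\eta^2$, we have
\[ \int q_\alpha(C_i,L_i(y))\,d\gamma(y)=q_\eta(C_i,z_i)\le e^{-36u^2/2}. \]
Outside $\Omega_i$ the integrand exceeds $e^{-25u^2/2}$, so $\gamma(\Omega_i)\ge\frac12$.
For $\omega\in\{\pm1\}^h$, put
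\[ y_\omega=\frac1{\sqrt h}\sum_j\omega_jz_j,\qquad y_\omega^i=\frac1{\sqrt{h-1}}\sum_{j\ne i}\omega_i\omega_jz_j, \]
and note that $L_i(y^i_\omega)=\omega_iy_\omega$.

Suppose that $\bigcap_iC_i=\emptyset$.
We claim that every $\omega$ satisfies one of the $h+1$ inequalities
\begin{equation}\label{far}
\dist(y_\omega,\Omega_0)\ge\rho,\qquad\dist(y_\omega^i,\Omega_i)\ge\rho\quad(i\in[h]).
\end{equation}
If $\lambda_\alpha(C_i,\omega_iy_\omega)<4u$ for some $i$, then \eqref{lip} gives $\dist(y_\omega^i,\Omega_i)\ge\rho$.
Otherwise, consider any $y$ with $|y-y_\omega|\le\rho$.
By \eqref{lip}, we have $\lambda_\alpha(C_i,\omega_iy)\ge3u$ for all $i$, and hence $q_\alpha(C_i,\omega_iy)\le h^{-27/2}\le\frac1{100h}$.
By the union bound, the disjoint sets $D_\pm=\bigcap_{\omega_i=\pm1}C_i$ show that $y$ is splitting.
Thus $\dist(y_\omega,\Omega_0)\ge\rho$, which proves the claim.

So if $\bigcap_iC_i=\emptyset$, then one fixed inequality in \eqref{far} holds for at least a $\frac1{h+1}\ge e^{-u^2}$ fraction of all $\omega$.
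We bound the probability of this by Lemma \ref{signs} with $p=u^2\ge2$.
For the first inequality we take $m=h$.
For the others we condition on $(z_i,C_i)$ and take $m=h-1$, using that $(\omega_i\omega_j)_{j\ne i}$ is uniform when $\omega$ is.
Therefore
\[ \Pr\Big(\bigcap_iC_i=\emptyset\Big)\le(h+1)e^{-(N-1)(h-1)/72}\le\big(2e^{-(N-1)/144}\big)^h\le\big(2^{1-10r}\big)^h. \]
Lemma \ref{fh} now gives an $x$ with $\Pr(x\notin C)\le2^{1-2r}<\frac1{2h}$.

\smallskip
\emph{Step 3: the choice of $x$ and $\Omega$.}
We may assume that $\cF$ contains $X$, which is likely everywhere.
Divide $\R^n$ into finitely many cells according to which members of $\cF$ are likely.
A \emph{rule} is a map $z\mapsto C(z)\in\cF$ that is constant on each cell and for which $C(z)$ is likely at $z$.
Let $X_0\subseteq X$ be a finite set that realizes every pattern of membership in the sets of $\cF$ that occurs in $X$.
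Consider the finite game between rules and points $x\in X_0$ with payoff $\gamma\{z\mid x\notin C(z)\}$.
Step 2 applies to every mixture of rules.
By the minimax theorem, there is a probability measure $\tau$ on $X_0$ with
\[ \int\max\{\tau(X_0\setminus C)\mid C\in\cF\text{ is likely at }z\}\,d\gamma(z)<\frac1{2h}. \]
Let $\Omega$ be the set where the integrand is less than $1/h$, so that $\gamma(\Omega)\ge\frac12$.
Any $h$ of the sets $C\in\cF$ with $\tau(X_0\setminus C)<1/h$ meet.
Hence they all have a common point $x$.
\end{proof}

For a simple map $C\colon\R^n\to\cC$, let
\[ \miss(C)=\min_{x\in X}\gamma\{z\mid x\notin C(z)\}. \]
For $g\in\R^n$, let $C_g(\xi)=C(\eta g+\kappa\xi)$.
This map describes the random set $C(z)$ after a noisy observation $g$ of $z$.

\begin{lem}\label{step}
For every simple $C\colon\R^n\to\cC$ and every $\rho>0$,
\[ \miss(C)\le e^{-\rho^2/2}+e^{(b+\eta\rho/\kappa)^2/2}\,\sup_g\miss(C_g). \]
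\end{lem}
\begin{proof}
Let $\cF$ be the range of $C$, and fix an ordering of a finite set $X_0$ chosen as in Step 3.
Let $\phi(g)$ be the first point of $X_0$ that attains $\miss(C_g)$.
Then $\phi$ is simple.
Let $g$ and $\xi$ be independent Gaussian vectors, and put $z=\eta g+\kappa\xi$.
Then $z$ is Gaussian, and given $z$, the vector $g$ is distributed as $\eta z+\kappa\xi'$ with a Gaussian $\xi'$.
Computing $\Pr(\phi(g)\notin C(z))$ in two ways, we get
\begin{equation}\label{twoways}
\E\,q_\eta(C(z),z)=\E\miss(C_g).
\end{equation}
Take $x$ and $\Omega$ from Lemma \ref{center}.
By isoperimetry, $\dist(z,\Omega)>\rho$ has probability at most $e^{-\rho^2/2}$.
Suppose that $\dist(z,\Omega)\le\rho$ and $x\notin C(z)$.
Then $C(z)$ is not likely at any point of $\Omega$, so \eqref{lip} gives $\lambda_\eta(C(z),z)\le b+\eta\rho/\kappa$.
In other words, $q_\eta(C(z),z)\ge e^{-(b+\eta\rho/\kappa)^2/2}$.
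The lemma follows from \eqref{twoways} and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $\mu_j$ be the supremum of $\miss(z\mapsto C(z_0+\kappa^jz))$ over all $z_0\in\R^n$.
Define $\rho_0=R/2$ and $\rho_{j+1}=(\rho_j+2b\eta)/\kappa$.
We show by downward induction that $\mu_j\le2e^{-\rho_j^2/2}$; the case $j=0$ gives the theorem.

We have $b/\eta=\sqrt{108000\,hr\ln h}\le R/10$ and $1-\kappa\ge\eta^2/2$.
Hence $\eta\rho_j\ge b$ for all $j$, and
\[ \kappa^j\rho_j=\frac R2+2b\eta\sum_{i=0}^{j-1}\kappa^i\le\frac R2+\frac{4b}\eta\le0.9R. \]
The hypothesis, applied to the ball around $z_0$, gives $\mu_j\le\gamma\{z\mid|z|>R\kappa^{-j}\}$.
If $j$ is large enough in terms of $n$, this is at most $e^{-(0.9R\kappa^{-j})^2/2}\le e^{-\rho_j^2/2}$, which starts the induction.
For the inductive step, $\eta^2+\kappa^2=1$ gives
\[ \rho_{j+1}^2-\rho_j^2-\Big(b+\frac{\eta\rho_j}\kappa\Big)^2\ge\frac{4b\eta\rho_j}{\kappa^2}-\frac{2b\eta\rho_j}\kappa-b^2\ge b^2\ge2\ln2. \]
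So by Lemma \ref{step},
\[ \mu_j\le e^{-\rho_j^2/2}+e^{(b+\eta\rho_j/\kappa)^2/2}\cdot2e^{-\rho_{j+1}^2/2}\le2e^{-\rho_j^2/2}.\qedhere \]
\end{proof}

\bigskip
\noindent
\textbf{\large The upper bound}
\smallskip

Set $R=4000\sqrt{hr\ln h}$ and $t=\lceil128hR^2\ln h\rceil=O(h^2r\log^2h)$.
We will prove that $r_k\le2tk$.
First we treat random partitions into $h$ parts.

\begin{lem}\label{color}
Let $n\ge ht/2$, and color the (not necessarily distinct) points $v_1,\ldots,v_n\in X$ independently and uniformly with $h$ colors.
The hulls of the $h$ color classes have empty intersection with probability at most $3he^{-R^2/8}$.
\end{lem}
\begin{proof}
Let $z\in\R^n$ be Gaussian, with coordinates $z_j$.
Choose $\theta$ with $\Pr(z_j>\theta)=1/h$, and put $s=1/\sqrt{2\ln h}$.
By \eqref{shift} in dimension one,
\[ \Pr(z_j>\theta+s)\ge e^{-(\sqrt{2\ln h}+s)^2/2}=\frac{e^{-1-s^2/2}}h\ge\frac1{4h}. \]
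Call a vector \emph{rich} if at least $n/(8h)$ of its coordinates exceed $\theta+s$.
By the Chernoff bound, $z$ fails to be rich with probability at most $e^{-n/(32h)}\le e^{-R^2/8}$.
Define $C(z)=\conv\{v_j\mid z_j>\theta\}$ if $z$ is rich, and $C(z)=X$ otherwise.

Let $z^1,\ldots,z^h$ be rich vectors in a ball of radius $R$.
For each $i\ge2$, at most $(2R/s)^2=8R^2\ln h$ indices $j$ satisfy both $z_j^1>\theta+s$ and $z_j^i\le\theta$.
Since $n/(8h)\ge8hR^2\ln h$, some $j$ satisfies $z^i_j>\theta$ for all $i$, and then $v_j\in\bigcap_iC(z^i)$.
As the Helly number is at most $h$, the map $C$ satisfies the hypothesis of Theorem \ref{local}.
We obtain a point that lies outside $\conv\{v_j\mid z_j>\theta\}$ with probability at most $3e^{-R^2/8}$.
Each color class is distributed as $\{v_j\mid z_j>\theta\}$, so the union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
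Let $P$ be a nonempty finite multiset of points, whose elements we regard as distinct.
Let $n$ be a Poisson variable with mean $ht$.
Draw $n$ independent uniform elements of $P$ and color the draws independently and uniformly with $h$ colors.
The color classes are independent copies of a set $S$ that consists of a Poisson number of uniform draws, with mean $t$.
We have $\Pr(n<ht/2)\le e^{-ht/8}\le e^{-R^2/8}$.
So by Lemma \ref{color}, the hulls of the classes have empty intersection with probability at most $4he^{-R^2/8}\le(2^{-8r-1})^h$.
Lemma \ref{fh} gives a point $x$ with
\begin{equation}\label{select}
\Pr(x\in\conv(S))\ge\tfrac12.
\end{equation}

Now let $|P|\ge2tk$.
The set $S$ contains the elements of $P$ independently, each with probability $1-e^{-t/|P|}\le\frac1{2k}$.
Put each element of $P$ into one of $2k$ parts, independently and uniformly.
By \eqref{select} and the monotonicity of the hull, each part has $x$ in its hull with probability at least $\frac12$.
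So in some outcome at least $k$ parts have $x$ in their hulls.
We keep $k$ of these and add all other elements to one of them.
\end{proof}

\bigskip
\noindent
\textbf{\large The lower bound}
\smallskip

Our example is a product convexity, a classical construction (see \cite{Vel}).
The points are chosen at random, as is usual in lower bounds for hitting sets and $\eps$-nets.

\begin{proof}[Proof of Theorem \ref{lower}]
Put $s=hd$, $K=h4^d$, $n=Ks^2$ and $m=Kn+1$.
Let $X=[h]^m$, and let the convex sets be the products $A_1\times\dots\times A_m$ with arbitrary $A_j\subseteq[h]$.
The hull of a set is the product of its projections.
Thus the hulls of several sets meet if and only if in each coordinate some value is taken on all of these sets.
It follows that the Helly number is $h$.
The halfspaces $\{x\mid x_j\in A\}$ show that $S_3$ and $S_4$ hold.

Consider $10d$ points.
If a partition into two parts has disjoint hulls, then its first part is cut out by a condition $x_j\in A$.
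There are at most $m2^h\le2d^6\,32^d<2^{10d}$ such conditions, so the Radon number is at most $10d$.

Choose $v_1,\ldots,v_n\in X$ independently and uniformly.
By the hull of $I\subseteq[n]$ we mean $\conv\{v_i\mid i\in I\}$, and we call $I$ \emph{small} if $|I|\le s$.
Fix $K$ disjoint small sets.
As $(1-1/h)^s\ge4^{-d}$, a given value is taken in a given coordinate on all $K$ of them with probability at most $(1-4^{-d})^K\le e^{-h}$.
So their hulls meet with probability at most $(he^{-h})^m\le2^{-m}$.
There are at most $(K+1)^n<2^m$ choices for the $K$ sets.
Hence we can fix the $v_i$ so that no $K$ disjoint small sets have intersecting hulls.

Let $k\ge2h^2d\,4^d=2n/s$, and let $P$ consist of $\lfloor ks/(2n)\rfloor$ copies of each $v_i$.
Then $ks/4\le|P|\le ks/2$.
Suppose that $P$ has a partition into $k$ parts whose hulls all contain a point $x$.
Take a maximal family of disjoint small sets whose hulls contain $x$, and let $T$ be its union.
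Then $|T|<Ks=n/s$, and $T$ meets every small set whose hull contains $x$.
Therefore each part has more than $s$ elements or contains a copy of some $v_i$ with $i\in T$.
There are fewer than $|P|/s$ parts of each kind, so $k<2|P|/s\le k$, a contradiction.
Thus $r_k>|P|\ge hdk/4$.
\end{proof}

\bigskip
\noindent
\textbf{\large Concluding remarks}
\smallskip

By \eqref{select} and Markov's inequality, for every nonempty finite $P$ some point lies in the hull of $4t$ independent uniform elements of $P$ with probability at least $\frac14$.
The greedy argument of \cite{ABFK} turns this into weak $\eps$-nets of size at most $4\eps^{-4t}$.
Namely, while some convex set $C$ with $|C\cap P|\ge\eps|P|$ avoids the net, we add the point obtained for $C\cap P$.
It pierces the hulls of at least an $\eps^{4t}/4$ fraction of all $4t$-tuples from $P$, none of which was pierced before.
So the exponent is $O(r^3\log^2r)$ in every convexity space.
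Polynomial exponents were obtained for separable spaces in \cite{CHJL,KS}.

P\'alv\"olgyi \cite{Pal} also asked how large the fractional Helly number can be in terms of $r$ and $h$.
By a theorem of Holmsen \cite{Holmsen}, it is at most the colorful Helly number.
This is the least $m$ such that among any $m$ finite families of convex sets whose transversals are all intersecting, some family is intersecting.
The bound from \cite{HL} is about $r^{r^{\log r}}$, and the doubling idea of Lemma \ref{fh} improves it to $h2^r\lceil\log_2h\rceil$.
To see this, say that a list of families has \emph{level} $j$ if every selection of at most $j$ sets from each family is intersecting.
Given such a list, take a maximal collection of non-intersecting selections, each with at most $h$ sets in total and at most $2j$ per family, such that no family takes part in two selections.
There are fewer than $2^r$ of them, since otherwise we could split each into two halves with at most $j$ sets per family and contradict Lemma \ref{cube}.
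Deleting the fewer than $h2^r$ families involved leaves a list of level $2j$.
If we start with $h2^r\lceil\log_2h\rceil$ families at level $1$, then some family survives to level at least $h$, and it is intersecting.
Exponential growth in $r$ is necessary, as axis-parallel boxes show \cite{Survey}.

We have not determined the order of $c(r)$: Theorems \ref{main} and \ref{lower} differ by a factor of order $h\log^2h$.
The factor $h$ enters in Step 2 of Lemma \ref{center}, where a signed sum of $h$ vectors has correlation only $1/\sqrt h$ with each of them.
If Theorem \ref{local} holds with $R$ of order $\sqrt r$ up to logarithmic factors, then $c(r)$ is $r^2$ up to logarithmic factors.
We do not know whether it does.

\end{document}
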